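\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\re}{\operatorname{Re}}

\title{On optimal rates in data assimilation with Gaussian process priors:\\ the $2D$ Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a periodic two-dimensional Navier--Stokes flow from $N$ noisy velocity measurements taken in a time window $(T_0,T]$ with $T_0>0$. For initial conditions in an $H^\alpha$-ball of radius $U$, the minimax error at time $t$ is shown to be asymptotic to $U(2\nu T_0/\log N)^{\alpha/2}$ at $t=0$, equal to $N^{-t/(2T_0)+o(1)}$ for $0<t\le T_0$, and of order $N^{-1/2}$ for $t>T_0$. One Gaussian process posterior attains the optimal order at $t=0$ and the optimal exponent at all positive times. These exponents are also attained by priors that do not depend on $N$. The proofs rest on a backward stability estimate for the Navier--Stokes equations whose H\"older exponent is exactly that of the heat equation.
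\end{abstract}

\section{Introduction}

Bayesian data assimilation reconstructs the states of a dynamical system by placing a prior on its initial condition and conditioning on measurements \cite{CDRS09,S10}. A basic example is the incompressible Navier--Stokes system on the torus $\Omega=(\R/2\pi\mathbb Z)^2$,
\begin{equation}\label{ns}
\frac{du}{dt}+\nu Au+B(u,u)=f,\qquad u(0)=\theta,
\end{equation}
with known viscosity $\nu>0$, known forcing $f$, and solution $u=u_\theta$. One observes $Z^{(N)}=(Y_i,t_i,X_i)_{i=1}^N$, where
\begin{equation}\label{model}
Y_i=u_\theta(t_i,X_i)+\varepsilon_i,\qquad \varepsilon_i\sim^{iid}N(0,I_{\R^2}).
\end{equation}
The design points are independent of the noise and drawn iid from the uniform distribution $\mu$ on $(T_0,T]\times\Omega$, or on $\{T\}\times\Omega$ if $T_0=T>0$. The aim is to infer $u_\theta(t)$ at all times, including those before the first measurement.

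Nickl and Titi \cite[Theorem 3]{NT24} proved posterior consistency in this model. For Gaussian priors of regularity $\alpha\ge2$, shrunk by the factor $N^{-1/(2\alpha+2)}$, they obtained the rate $(\log N)^{-1/2}$ for the state at every time. For $T_0>0$, $f=0$ and $\nu=1/2$ they also gave a minimax lower bound of order $(\log N)^{-1}$ for the initial condition over $H^2$-balls. When $T_0=0$ the problem is only mildly ill-posed. In that case Konen and Nickl \cite{KN25}, building on \cite{N24}, obtained polynomial rates for $\theta$ and a Bernstein--von Mises theorem at positive times. Extensions to misspecified models and dependent noise are in \cite{SS26,J26}. For $T_0>0$ we know of no improvement on \cite{NT24}, although the corresponding problem for the linear heat equation is well understood \cite{GK99,KVV13}.

We show that for $T_0>0$, and for all $\nu$ and $f$, the minimax $L^2$-error for $u_\theta(t)$ over $\|\theta\|_{H^\alpha}\le U$ is
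\begin{equation}\label{summary}
\begin{cases}
(1+o(1))\,U\,(2\nu T_0/\log N)^{\alpha/2},& t=0,\\
N^{-t/(2T_0)+o(1)},& 0<t\le T_0,\\
\text{of order }N^{-1/2},& t>T_0.
\end{cases}
\end{equation}
For the priors of \cite{NT24} we improve the posterior rate to $(\log N)^{-\alpha/2}$ at $t=0$ and to a power of $N$ at each $t>0$. A Whittle--Mat\'ern prior shrunk only by the factor $1/\log N$ attains the order at $t=0$ and all the exponents in \eqref{summary}. The exponents are still attained without any shrinkage. We also obtain the minimax rate for the initial condition when $T_0=0$.

The main analytical ingredient is a logarithmic convexity inequality for the difference of two solutions. H\"older estimates for the backward Navier--Stokes equations go back to Knops and Payne \cite{KP68}, but their exponent deteriorates with the size of the solutions; see the discussion in \cite{C11}. Function-theoretic proofs of convexity estimates are also classical \cite{KP60,AN63,M75}, and give an exponent governed by the angle of analyticity. We obtain the exponent of the heat equation by combining analyticity in time \cite{FT79} with an energy estimate along almost vertical complex rays. The statistical proofs require, in addition, that both the entropy of the model and the negative logarithm of the relevant prior mass be polylogarithmic in $N$. The lower bounds come from the Borsuk--Ulam theorem.

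Subsection \ref{sec:stab} states the stability theorems, Subsection \ref{sec:stat} states the statistical results, and Section \ref{sec:proofs} contains the proofs.

\section{Main results}

\subsection{Sharp backward stability for the $2D$ Navier--Stokes equations}\label{sec:stab}

Let $H$ be the space of divergence free, mean zero vector fields in $L^2(\Omega)^2$, with norm $\|\cdot\|$ and Leray projector $\mathbb P$. Put $A=-\Delta$ on $H$ and $B(v,w)=\mathbb P[(v\cdot\nabla)w]$. The operator $A$ has a real orthonormal eigenbasis $(e_j)$ with integer eigenvalues $1=\lambda_1\le\lambda_2\le\cdots$, which satisfy $\lambda_j\simeq j$ and include all squares. We write $H^r$ for the scale of spaces normed by $\|v\|_r=\|A^{r/2}v\|$, and $\BB_r(R)$ for the closed ball of radius $R$ in $H^r$. Let $P_\Lambda$ be the projection onto $E_\Lambda=\operatorname{span}\{e_j:\lambda_j\le\Lambda\}$, and let $Q_\Lambda=I-P_\Lambda$.

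Fix $f\in H$, a prediction horizon $T_p\ge T$, and $s\in(1,2)$. Constants $c,C>0$ may depend on $\nu,f,s,T_0,T,T_p$, on the base prior, and on the radii and regularity indices in the hypotheses, except where such a dependence is displayed. The Sobolev inequalities give $\|v\|_\infty\le C\|v\|_s$ and, for real or complex fields,
\begin{equation}\label{bil}
\begin{aligned}
\|B(v,w)\|_{-1}+\|B(w,v)\|_{-1}&\le C\|v\|_\infty\|w\|,\\
\|B(v,w)\|+\|B(w,v)\|&\le C\|v\|_s\|w\|_1 .
\end{aligned}
\end{equation}
For real $w\in H^2$ one has the energy and enstrophy identities
\begin{equation}\label{orth}
\langle B(w,w),w\rangle=\langle B(w,w),Aw\rangle=0 .
\end{equation}
For $\theta\in H^1$, equation \eqref{ns} has a unique strong solution $u_\theta\in C([0,T_p],H^1)\cap L^2([0,T_p],H^2)$ with $u_\theta'\in L^2([0,T_p],H)$. See \cite{CF88} for these facts. We need the following version of the classical regularity theory.

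\begin{proposition}\label{reg}
Let $R\ge1$ and $\theta\in\BB_s(R)$.

A) We have $\sup_{t\le T_p}\|u_\theta(t)\|_s\le CR^2$, with $C$ independent of $R$.

B) There are $m\in(0,1/2]$ and $M<\infty$, depending on $R$, with the following property. For each $\tau\in(0,T_p]$, the solution $u_\theta$ extends to a continuous map from the rhombus
\[
D_\tau=\{t+iy:\ 0\le t\le\tau,\ |y|\le m\min(t,\tau-t)\}
\]
to the complexification of $H^s$, with norm at most $M$. The extension is holomorphic and solves \eqref{ns} in a neighbourhood of $D_\tau\setminus\{0\}$.
\end{proposition}

\begin{theorem}\label{stab}
Let $R\ge1$, $0<\tau\le T_p$, $\vartheta\in\BB_s(R)$ and $w=u_\theta-u_\vartheta$. The constants below do not depend on $\tau$.

A) Let $\theta\in\BB_s(R)$, and suppose that $\|w(0)\|\le a$ and $\|w(\tau)\|\le ae^{-b\tau}$ for some $a>0$, $b\ge0$. Then for all $\gamma\in[1/2,1)$ and $t\in[0,\tau]$,
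\begin{equation}\label{convex}
\|w(t)\|\le a\exp\Big\{-bt+\frac{C}{1-\gamma}\Big(\sqrt b+\frac1{1-\gamma}\Big)\min(t,\tau-t)^\gamma\Big\},
\end{equation}
where $C$ is independent of $a,b,\gamma$. In particular, taking $\gamma=1/2$, if $\|w(0)\|\le a$ and $\|w(\tau)\|\le\epsilon\le a$, then
\begin{equation}\label{holder}
\|w(t)\|\le e^{C\sqrt{1+\log(a/\epsilon)}}\;a^{1-t/\tau}\,\epsilon^{t/\tau}.
\end{equation}

B) Let $\theta\in H^s\setminus\{\vartheta\}$ be arbitrary. With constants independent of $\theta$, and $cT_p\le1$, we have for $0\le t\le\tau$
\begin{gather}
\|w(\tau)\|\le C\|w(t)\|,\qquad \|w(t)\|\le C\|w(0)\|^{1-ct}\|w(\tau)\|^{ct},\label{crude}\\
\log\frac{\|w(0)\|}{\|w(\tau)\|}\le C\,\frac{\|w(0)\|_1^2}{\|w(0)\|^2}.\label{freq}
\end{gather}
\end{theorem}

Part B) follows the method of Bardos and Tartar \cite{BT73}, as does \cite[Theorem 1]{NT24}. Its point is that only one of the two solutions needs an a priori bound, which is what allows us to treat priors without shrinkage. Part A) is the main estimate. The next theorem shows that its exponent $t/\tau$ cannot be raised in the neighbourhood of any solution.

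\begin{theorem}\label{pairs}
Let $R\ge1$ and $\vartheta\in\BB_s(R)$. For every sufficiently large eigenvalue $\Lambda$ of $A$ and every $0<r\le R\Lambda^{-s/2}$, there is $h\in E_\Lambda$ with $\|h\|=r$ such that $w=u_{\vartheta+h}-u_{\vartheta-h}$ satisfies
\[
\Big|\log\frac{\|w(t)\|}{2r}+\nu\Lambda t\Big|\le C\sqrt\Lambda\,\log\Lambda,\qquad 0\le t\le T_p .
\]
\end{theorem}

The exponential instability in \cite[Theorem 2]{NT24} comes from flows whose non-linear term vanishes. It is conjectured there, for $f=0$, that the phenomenon persists when this term is present. Theorem \ref{pairs} establishes it near every solution and for every forcing.

\subsection{Posterior contraction and minimax rates}\label{sec:stat}

Write $P_\theta^N$ for the law of $Z^{(N)}$. A prior $\Pi$ gives rise to the posterior
\[
d\Pi(\theta|Z^{(N)})\propto\exp\Big\{-\frac12\sum_{i=1}^N|Y_i-u_\theta(t_i,X_i)|^2\Big\}\,d\Pi(\theta)
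\]
and to the posterior mean state $\bar u_N(t)=E^\Pi[u_\theta(t)|Z^{(N)}]$.

\begin{condition}\label{prior}
The prior is the law of $\rho_N\theta'$, where $\theta'$ is a centred Gaussian field with reproducing kernel Hilbert space $\cH$, and one of the following holds.

(a) The field $\theta'$ takes values in $H^2$, the space $\cH$ embeds continuously into $H^\alpha$ for some $\alpha\ge2$, and $\rho_N=N^{-1/(2\alpha+2)}$.

(b) We have $\theta'=\sum_j\lambda_j^{-\alpha/2}g_je_j$ with $g_j\sim^{iid}N(0,1)$ and $\alpha>2$, so that $\cH=H^\alpha$, and $N^{-1/(2\alpha+2)}\le\rho_N\le1$.
\end{condition}

Case (a) is Condition 1 of \cite{NT24}. Set
\[
\delta_N=\frac{\max(\rho_N^{-1},\log N)}{\sqrt N},\qquad R_N=\max(1,\rho_N\log N).
\]

\begin{theorem}\label{main}
Let $0<T_0\le T$ and $U>0$, and assume Condition \ref{prior}. There is a constant $C$ such that the posterior probability of the set of $\theta$ satisfying all of
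\begin{align}
\|u_\theta(t)-u_{\theta_0}(t)\|&\le CR_N(\log N)^{-\alpha/2},&&0\le t\le T_p,\label{r1}\\
\|u_\theta(t)-u_{\theta_0}(t)\|&\le e^{C\sqrt{\log N}}\,\delta_N^{\min(t/T_0,1)},&&0\le t\le T_p,\label{r2}\\
\|u_\theta(t)-u_{\theta_0}(t)\|&\le CR_N^6\,\delta_N\,(t-T_0)^{-1/2},&&T_0<t\le T_p,\label{r3}
\end{align}
tends to one in $P^N_{\theta_0}$-probability, uniformly in $\|\theta_0\|_\cH\le U$. The same three bounds hold for $\|\bar u_N(t)-u_{\theta_0}(t)\|$, with probability tending to one uniformly in such $\theta_0$.
\end{theorem}

Three choices of prior give the following rates at a fixed time $t$.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|ccc}
 & $t=0$ & $0<t\le T_0$ & $t>T_0$\\ \hline
(a) & $(\log N)^{-\alpha/2}$ & $N^{-\frac{\alpha}{2\alpha+2}\frac{t}{T_0}+o(1)}$ & $N^{-\frac{\alpha}{2\alpha+2}}$\\
(b), $\rho_N=1/\log N$ & $(\log N)^{-\alpha/2}$ & $N^{-\frac{t}{2T_0}+o(1)}$ & $N^{-1/2}\log N$\\
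(b), $\rho_N=1$ & $(\log N)^{1-\alpha/2}$ & $N^{-\frac{t}{2T_0}+o(1)}$ & $N^{-1/2}(\log N)^7$
\end{tabular}
\end{center}

To state the optimality results, consider the minimax error probability
\[
\mathcal R_N(t,r)=\inf_{\tilde u}\ \sup_{\theta\in\BB_\alpha(U)}P_\theta^N\big(\|\tilde u-u_\theta(t)\|\ge r\big),
\]
where the infimum is over all, possibly randomised, estimators. Call a positive sequence $r_N$ \emph{attainable} at time $t$ if $\mathcal R_N(t,r_N)\to0$, and \emph{unattainable} if $\liminf_N\mathcal R_N(t,r_N)\ge1/2$.

\begin{theorem}\label{minimax}
Let $0<T_0\le T$, $\alpha>1$ and $U>0$.

A) At $t=0$, the sequence $\kappa U(2\nu T_0/\log N)^{\alpha/2}$ is attainable for $\kappa>1$ and unattainable for $\kappa<1$.

B) There is $C$ such that at each $t\in(0,T_0]$ the sequence $N^{-t/(2T_0)}e^{C\sqrt{\log N}}$ is attainable and the sequence $N^{-t/(2T_0)}e^{-C\sqrt{\log N}\log\log N}$ is unattainable.

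C) At each $t\in(T_0,T_p]$, a sequence $r_N$ is attainable if $\sqrt Nr_N\to\infty$ and unattainable if $\sqrt Nr_N\to0$.

The lower bounds also hold on $\vartheta+\BB_\alpha(U)$, for every $\vartheta\in H^\alpha$.
\end{theorem}

For $\alpha>2$, the proof shows that the constant in A) is attained by spectral truncation of a draw from the posterior in the second row of the table. For $\alpha=2$, Part A) closes the gap between the upper and lower bounds of \cite{NT24}.

The remaining case $T_0=0$ is simpler. It uses the Lipschitz stability in $H^{-1}$ found by Konen and Nickl \cite{KN25}, together with the prior scaling that \cite{N23} prescribes for one-smoothing forward maps (used for subdiffusion in \cite{LZJ26}).

\begin{theorem}\label{zero}
Let $0=T_0<T$, take $\theta'$ as in Condition \ref{prior}(b), and let $\rho_N=N^{-1/(2\alpha+4)}$. Uniformly in $\theta_0\in\BB_\alpha(U)$, the posterior contracts at rate $N^{-\alpha/(2\alpha+4)}$ in the distance $\sup_{t\le T_p}\|u_\theta(t)-u_{\theta_0}(t)\|$. For small $c>0$, the sequence $cN^{-\alpha/(2\alpha+4)}$ is unattainable at $t=0$.
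\end{theorem}

\begin{remark}[What is not proved]
For $0<t\le T_0$ we determine the exponent of the minimax rate but not its sub-polynomial factor. For $t>T_0$ our bound for the posterior loses a logarithm, and the rate $N^{-1/2}$ is obtained by a one-step correction. For $\rho_N=1$ we do not claim that \eqref{r1} is sharp. Finally, by \eqref{crude}, the bound \eqref{r1} also holds for the solution started from the posterior mean $\bar u_N(0)$, which is the estimator in \cite{NT24}. We prove \eqref{r2} and \eqref{r3} for $\bar u_N(t)$ only.
\end{remark}

\section{Proofs}\label{sec:proofs}

For $\theta,\vartheta\in\BB_s(R)$ and $\bar u=(u_\theta+u_\vartheta)/2$, the difference $w=u_\theta-u_\vartheta$ solves
\begin{equation}\label{secant}
w'+\nu Aw+\cB(t)w=0,\qquad \cB(t)v=B(\bar u(t),v)+B(v,\bar u(t)).
\end{equation}
By \eqref{bil} and Proposition \ref{reg}A), $\|\cB(t)v\|_{-1}\le CR^2\|v\|$. The energy inequality and Duhamel's formula therefore give, for $0\le t\le t+\eta\le T_p$ and with $C$ independent of $R\geq1$,
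\begin{equation}\label{heat}
\begin{aligned}
\|w(t+\eta)\|&\le e^{CR^4\eta}\|w(t)\|,\\
\|w(t+\eta)-e^{-\nu\eta A}w(t)\|&\le CR^2\sqrt\eta\,e^{CR^4\eta}\|w(t)\|.
\end{aligned}
\end{equation}

\subsection{Proof of Theorem \ref{stab}}

\textbf{A)} By Proposition \ref{reg}B), equation \eqref{secant} holds on $D_\tau\setminus\{0\}$, with $\|\cB(z)v\|_{-1}\le C\|v\|$. Put
\[
\beta=\sqrt b+\frac1{1-\gamma},\qquad \kappa=\frac{m}{16\beta},\qquad F(z)=\log\frac{\|w(z)\|}{a}+b\re z .
\]
The function $F$ takes values in $[-\infty,\infty)$, is upper semicontinuous on $D_\tau$, and is subharmonic in the interior. By hypothesis $F(0)\le0$ and $F(\tau)\le0$.

Let $z=t+iy$ be a boundary point of $D_\tau$ other than $0$ and $\tau$. Thus $|y|=m\sigma$, where $\sigma=\min(t,\tau-t)>0$. We compare $z$ with the real point $t'=t-\kappa|y|\in(0,\tau)$.

\emph{Step 1: an almost vertical ray.} The segment $r\mapsto t'+r(\kappa\pm i)$, $0\le r\le|y|$, joins $t'$ to $z$ within $D_\tau$. Along it,
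\[
\frac12\frac d{dr}\|w\|^2=-\nu\kappa\|w\|_1^2-\re\big[(\kappa\pm i)\langle\cB w,w\rangle\big]
\le-\nu\kappa\|w\|_1^2+C\|w\|\,\|w\|_1\le\frac C\kappa\|w\|^2 .
\]
Since $\sigma\le\max(1,T_p)\sigma^\gamma$, it follows that
\begin{equation}\label{ray}
F(z)\le F(t')+(C/\kappa+b\kappa)|y|\le F(t')+C\beta\sigma^\gamma .
\end{equation}

\emph{Step 2: a harmonic barrier.} Let $\Psi(\zeta)=\re[\zeta^\gamma+(\tau-\zeta)^\gamma]-\tau^\gamma$. This function is continuous on $D_\tau$, harmonic in the interior and even in $\operatorname{Im}\zeta$. It satisfies $\Psi(0)=\Psi(\tau)=0$ and $\Psi(t)\le\sigma^\gamma$.

On the vertical segment from $t$ to $z$, the arguments of $\zeta$ and $\tau-\zeta$ are at most $\arctan(1/2)<\pi/6$ in modulus. Hence
\[
\partial_y^2\Psi=\gamma(1-\gamma)\re\big[\zeta^{\gamma-2}+(\tau-\zeta)^{\gamma-2}\big]\ge\tfrac14(1-\gamma)\sigma^{\gamma-2},
\]
and so $\Psi(z)-\Psi(t)\ge(1-\gamma)m^2\sigma^\gamma/8$. On $[t',t]$ we have $\Psi'\ge-(\tau-t)^{\gamma-1}\ge-\sigma^{\gamma-1}$, so $\Psi(t)-\Psi(t')\ge-\kappa m\sigma^\gamma$. As $\kappa\le(1-\gamma)m/16$, we obtain
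\begin{equation}\label{barrier}
\Psi(z)-\Psi(t')\ge\tfrac1{16}(1-\gamma)m^2\sigma^\gamma .
\end{equation}

\emph{Step 3: the maximum principle.} Let $G=F-K\Psi$, where $K=C'\beta/(1-\gamma)$. If $C'$ is large enough, \eqref{ray} and \eqref{barrier} give $G(z)<G(t')$ whenever $G(z)$ is finite. The maximum of $G$ over $D_\tau$ is attained on the boundary, and we have just shown that a finite maximum can only be attained there at $0$ or $\tau$. Hence $G\le0$. On the real axis this says $F(t)\le K\min(t,\tau-t)^\gamma$, which is \eqref{convex}.

\medskip
\textbf{B)} We use the following form of the Dirichlet quotient argument of \cite{BT73}. The role of \eqref{orth} for such quotients is familiar from \cite{CFKM97}.

\begin{lemma}\label{dq}
Let $w$ be a real strong solution of $w'+\nu Aw=g+g_0$ on a subinterval of $[0,T_p]$, with non-zero initial value. Suppose that $\|g\|\le M\|w\|_1$ and $\langle g_0,w\rangle=\langle g_0,Aw\rangle=0$. Then $w$ never vanishes, and $\ell=\log\|w\|$ and $\Phi=\|w\|_1^2/\|w\|^2$ satisfy
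\begin{equation}\label{dq1}
\Phi'\le C\Phi,\qquad|\ell'+\nu\Phi|\le M\sqrt\Phi,
\end{equation}
\begin{equation}\label{dq2}
c(t-r)\Phi(t)-C\le\ell(r)-\ell(t)\le C\Phi(r)\qquad(r\le t).
\end{equation}
The constants depend only on $M,\nu,T_p$.
\end{lemma}

\begin{proof}
As long as $w\ne0$, put $\xi=Aw-\Phi w$. This vector is orthogonal to both $w$ and $g_0$, so
\[
\frac12\Phi'=\frac{\langle w',\xi\rangle}{\|w\|^2}=\frac{-\nu\|\xi\|^2+\langle g,\xi\rangle}{\|w\|^2}\le\frac{M^2}{4\nu}\Phi .
\]
The second bound in \eqref{dq1} follows by testing the equation with $w$. Since $\Phi\ge1$, it gives $\nu\Phi/2-C\le-\ell'\le C\Phi$. By the first bound, $c\Phi(t)\le\Phi\le C\Phi(r)$ on $[r,t]$, and integration gives \eqref{dq2}. In particular $\ell$ stays bounded below, so $w$ cannot reach zero.
\end{proof}

The lemma applies to $w=u_\theta-u_\vartheta$ with
\[
g=-B(u_\vartheta,w)-B(w,u_\vartheta),\qquad g_0=-B(w,w),
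\]
by \eqref{bil} and \eqref{orth}. Here $M$ depends only on the bound for $\vartheta$. The two sides of \eqref{dq2} give the first inequality in \eqref{crude} and \eqref{freq}, respectively. Next put $X=\ell(0)-\ell(t)$ for $t>0$. Applying \eqref{dq2} on $[t,\tau]$ and then on $[0,t]$,
\[
\ell(0)-\ell(\tau)\le X+C\Phi(t)\le C'(X+C)/t .
\]
This rearranges to the second inequality in \eqref{crude}. \qed

\subsection{Proof of Theorem \ref{pairs}}

We use the Borsuk--Ulam theorem in the way it is used to bound non-linear widths from below \cite{DHM89}. The map $h\mapsto P_{\Lambda-1}u_{\vartheta+h}(T_p)$ is continuous from the sphere $\{h\in E_\Lambda:\|h\|=r\}$ to a space of dimension less than $\dim E_\Lambda$. Hence it takes the same value at some pair $\pm h$. Note that $\vartheta\pm h\in\BB_s(2R)$.

For the resulting difference $w$ we have $w(0)=2h\in E_\Lambda$ and $P_{\Lambda-1}w(T_p)=0$. In the notation of Lemma \ref{dq},
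\[
\Phi(0)\le\Lambda\le\Phi(T_p).
\]
By \eqref{dq1}, it follows that $\Phi\simeq\Lambda$ and $-\ell'\simeq\Lambda$ throughout $[0,T_p]$ when $\Lambda$ is large.

Put $F(t)=\ell(t)-\ell(0)+\nu\Lambda t$, $\eta=\Lambda^{-1/2}$ and $E=\sqrt\Lambda\log\Lambda$. By \eqref{dq1}, we have $\Phi\le\Lambda+C\sqrt\Lambda$ on $[0,\eta]$ and $\Phi\ge\Lambda-C\sqrt\Lambda$ on $[T_p-\eta,T_p]$. Therefore
\begin{equation}\label{ends}
F\ge-C\ \text{ on }[0,\eta],\qquad F(T_p-\eta)\ge F(T_p)-C .
\end{equation}
Now apply \eqref{convex} with $a=2r$, $b=(\ell(0)-\ell(\tau))/\tau\simeq\Lambda$ and $\gamma=1-1/\log\Lambda$. This gives
\begin{equation}\label{chord}
F(t)\le\frac t\tau F(\tau)+CE\min(t,\tau-t)^\gamma,\qquad 0\le t\le\tau\le T_p,\ \tau>0.
\end{equation}
Observe that $\eta^\gamma=\sqrt e\,\eta$. Taking $t=\eta$ in \eqref{chord} and using \eqref{ends}, we get $F(\tau)\ge-CE$ for all $\tau\in[\eta,T_p]$. Taking $\tau=T_p$ and $t=T_p-\eta$, we get $(\eta/T_p)F(T_p)\le C+CE\eta$, so $F(T_p)\le CE$. A last application of \eqref{chord} with $\tau=T_p$ gives $F\le CE$ on $[0,T_p]$. \qed

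\subsection{Proof of Theorem \ref{main}}

From now on $L=\log N$, and $N$ is large. Put $d(\theta,\vartheta)=\|u_\theta-u_\vartheta\|_{L^2(\mu)}$, so that the Kullback--Leibler divergence between $P^N_\theta$ and $P^N_\vartheta$ is $Nd(\theta,\vartheta)^2/2$. In case (b) of Condition \ref{prior} we choose $s<\alpha-1$, so that $E\|\theta'\|_s^2<\infty$ in both cases.

\subsubsection*{Entropy and prior mass}

The first lemma is a finite-time version of the squeezing argument used to bound the dimension of attractors \cite{L82,EFNT94}.

\begin{lemma}\label{entropy}
Let $T_0>0$, $R\ge1$ and $0<\epsilon<1$. Then $\BB_s(R)$ can be covered by at most $\exp\{C(R^4+\log(1/\epsilon))^2\}$ sets of $d$-diameter at most $\epsilon$, with $C$ independent of $R$.
\end{lemma}

\begin{proof}
Let $n=\lceil C'(R^4+\log(1/\epsilon))\rceil$, $\eta=T_0/n$ and $\Lambda=3/(\nu\eta)$. Then $J=\dim E_\Lambda\le Cn$. If $C'$ is large, \eqref{heat} shows that any two solutions starting in $\BB_s(R)$ satisfy
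\[
\|w(t+\eta)\|\le\|P_\Lambda w(t)\|+\tfrac14\|w(t)\| .
\]
Consider a set of such solutions whose values at time $t$ have diameter at most $r$ in $H$. By the volume bound in $E_\Lambda$, it splits into at most $17^J$ pieces on which $P_\Lambda u(t)$ has diameter at most $r/4$. At time $t+\eta$, each piece has diameter at most $r/2$.

After $n$ steps there are at most $17^{Jn}$ pieces, each of diameter at most $2^{1-n}R$ at time $T_0$. By \eqref{heat} their $d$-diameter is at most $e^{CR^4}2^{1-n}R$, which is at most $\epsilon$ if $C'$ is large.
\end{proof}

High frequencies in the initial condition feed low frequencies through the non-linearity, so they need not have a negligible effect at time $T_0$. The next lemma shows that this effect can be cancelled by a low-frequency correction of no greater size. The proof combines duality with a fixed point argument, as is customary in non-linear control theory \cite{FPZ95}.

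\begin{lemma}\label{fibre}
Let $T_0>0$ and $R\ge1$. There is $C_*$ such that the following holds whenever $0<\epsilon\le1/2$ and $\Lambda\ge C_*\log(1/\epsilon)$. For all $\theta_0,q\in\BB_s(R)$ with $P_\Lambda q=0$, there is $p\in E_\Lambda$ with
\[
\|p\|\le\|q\|,\qquad\|u_{\theta_0+p+q}(T_0)-u_{\theta_0}(T_0)\|\le\epsilon\|q\| .
\]
\end{lemma}

\begin{proof}
Let $\mathcal K=\{p\in E_\Lambda:\|p\|\le\|q\|\}$. For $p\in\mathcal K$ we have $\|p\|_s\le\Lambda^{s/2}\|q\|\le R$. Let $\cM=\cM_p:H\to H$ be the propagator from time $0$ to $T_0$ of the linear equation \eqref{secant} associated with the pair $(\theta_0+p+q,\theta_0)$.

The coefficient $\bar u$ depends continuously on $p$ in the space-time supremum norm, by \eqref{heat}, Proposition \ref{reg}A) and interpolation. By \eqref{bil} and the energy inequality, $p\mapsto\cM_p$ is then continuous in operator norm.

For $\psi\in H^1$, the vector $\cM^*\psi$ is the value at $T_0$ of the solution of
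\[
\phi'+\nu A\phi=-\cB(T_0-t)^*\phi,\qquad\phi(0)=\psi .
\]
By duality $\|\cB^*\phi\|\le C\|\phi\|_1$, so Lemma \ref{dq} applies. If $\|\cM^*\psi\|>\epsilon\|\psi\|$, the left side of \eqref{dq2} gives
\[
\|\cM^*\psi\|_1^2\le C\log(1/\epsilon)\|\cM^*\psi\|^2\le\tfrac12\Lambda\|\cM^*\psi\|^2
\]
for large $C_*$, and hence $\|Q_\Lambda\cM^*\psi\|\le\|P_\Lambda\cM^*\psi\|$. Combining this with the case $\|\cM^*\psi\|\le\epsilon\|\psi\|$, and using density, we obtain for every $\psi\in H$
\begin{equation}\label{dual}
\|Q_\Lambda\cM^*\psi\|^2\le\langle\Gamma\psi,\psi\rangle,\qquad\Gamma:=\cM P_\Lambda\cM^*+\epsilon^2I .
\end{equation}

Now take $\psi=\Gamma^{-1}\cM q$ and $\tilde p=-P_\Lambda\cM^*\psi$. Then $\cM(\tilde p+q)=\epsilon^2\psi$, and by \eqref{dual}
\[
\|\tilde p\|^2+\epsilon^2\|\psi\|^2=\langle\Gamma\psi,\psi\rangle=\langle q,Q_\Lambda\cM^*\psi\rangle\le\|q\|\,\langle\Gamma\psi,\psi\rangle^{1/2}.
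\]
Thus $\tilde p\in\mathcal K$ and $\|\cM(\tilde p+q)\|\le\epsilon\|q\|$. By Brouwer's theorem the continuous map $p\mapsto\tilde p$ has a fixed point. This proves the lemma, since $\cM_p(p+q)=u_{\theta_0+p+q}(T_0)-u_{\theta_0}(T_0)$.
\end{proof}

We use three standard facts about Gaussian measures (see \cite[Chapter 2]{GN16}). The first is the concentration inequality: for a continuous seminorm $|\cdot|$ and $x>0$,
\begin{equation}\label{borell}
\Pr\Big(|\theta'|>E|\theta'|+x\sup_{\|h\|_\cH\le1}|h|\Big)\le e^{-x^2/2}.
\end{equation}
The second is that translating a symmetric set by $\theta_0\in\cH$ reduces its prior mass by at most the factor $\exp(-\|\theta_0\|_\cH^2/(2\rho_N^2))$. The third is Anderson's inequality: decreasing the covariance increases the mass of symmetric convex sets. We also need that, for $\beta>1$ and $J\in\mathbb N$,
\begin{equation}\label{small}
\Pr\Big(\sum_j\lambda_j^{-\beta}g_j^2\le CJ^{1-\beta}\Big)\ge e^{-CJ}.
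\end{equation}
To see this, require $|g_j|\le(j/J)^{\beta/2}$ for $j\le J$ and apply Markov's inequality to the tail.

\begin{lemma}\label{mass}
Under the hypotheses of Theorem \ref{main}, there is $C_0$ such that
\begin{equation}\label{P1}
\Pi\big(\theta:\ d(\theta,\theta_0)\le C_0\delta_N,\ \|\theta\|_s\le C_0\big)\ge e^{-C_0N\delta_N^2}.
\end{equation}
\end{lemma}

\begin{proof}
(a) Here $N\delta_N^2=\rho_N^{-2}$, and the covariance of $\theta'$ is dominated by $CA^{-\alpha}$. Anderson's inequality and \eqref{small}, with $\beta=\alpha$ and $J\simeq\rho_N^{-2}$, give $\Pi(\|\theta\|\le C\delta_N)\ge\exp(-C\rho_N^{-2})$. By \eqref{borell}, intersecting with a large fixed ball of $H^s$ removes at most half of this lower bound. Translating by $\theta_0$ and using \eqref{crude} gives \eqref{P1}.

(b) By Markov's inequality there is a fixed $R$ such that, for every $\Lambda\ge1$, with prior probability at least $1/2$ the field $q=Q_\Lambda(\theta-\theta_0)$ satisfies
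\[
\|q\|_s\le R,\qquad\|q\|\le R(1+\rho_N\sqrt\Lambda)\Lambda^{-\alpha/2}.
\]
We may assume $R\ge\max(U,1)$. Take $\Lambda=C_*L$ and $J=\dim E_\Lambda\le CL$, and condition on such a value of $q$. Lemma \ref{fibre} with $\epsilon=1/N$, together with \eqref{crude}, provides $\theta^*=\theta_0+p+q$ with
\[
Q_\Lambda\theta^*=Q_\Lambda\theta,\quad d(\theta^*,\theta_0)\le C/N,\quad\|\theta^*\|_s\le3R,\quad\|P_\Lambda\theta^*\|_\alpha\le C(1+\rho_N\sqrt\Lambda).
\]
If $\|P_\Lambda\theta-P_\Lambda\theta^*\|\le1/N$, then $\theta$ belongs to the set in \eqref{P1}.

The vector $P_\Lambda\theta$ is independent of $q$, and its coordinates have variances $\rho_N^2\lambda_j^{-\alpha}\le1$. On the ball just described, its density is therefore at least $(2\pi)^{-J/2}\exp\{-C(\rho_N^{-2}+\Lambda)\}$. The ball has volume at least $(N\sqrt J)^{-J}$. By Fubini's theorem, the mass in \eqref{P1} is at least $\exp\{-C(\rho_N^{-2}+L^2)\}$, as required.
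\end{proof}

\subsubsection*{Contraction in the prediction distance}

The next statement is the testing argument of \cite{GGV00} (see also \cite{MNP21,N23}), with the growth of the regression functions made explicit. Covering numbers are denoted by $\mathcal N$.

\begin{proposition}\label{contract}
Let $\theta_0\in\BB_s(U)$, and let $\delta_N>0$ and $R_N\ge1$ be sequences with $N\delta_N^2\to\infty$. Let $\Pi=\Pi_N$ be priors on $H^s$ with $\sup_N\int\|\theta\|^2d\Pi_N<\infty$ that satisfy \eqref{P1}, and put $K=2(C_0+C_0^2+2)$. Suppose that, for some $C_1\geq1$, there are sets $\Theta_N\subset\BB_s(C_1R_N)$ with
\[
\Pi(\Theta_N^c)\le e^{-KN\delta_N^2},\qquad\log\mathcal N(\Theta_N,d,C_1\delta_N)\le C_1R_N^8N\delta_N^2 .
\]
Then for large $C$ the sets $G_N=\{\theta\in\Theta_N:d(\theta,\theta_0)\le CR_N^6\delta_N\}$ satisfy
\[
P_{\theta_0}^N\Big(\int_{G_N^c}(1+\|\theta\|)\,d\Pi(\theta|Z^{(N)})>e^{-N\delta_N^2}\Big)\to0,
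\]
uniformly over those $\theta_0$ for which the hypotheses hold with the same constants.
\end{proposition}

\begin{proof}
Let $\mathcal L(\theta)=dP_\theta^N/dP_{\theta_0}^N$. Average $\log\mathcal L$ against the prior conditioned on the set in \eqref{P1}. The result is a sum of iid variables, with mean at least $-C_0^2N\delta_N^2/2$ and variance at most $CN\delta_N^2$. The inequalities of Jensen and Chebyshev give
\begin{equation}\label{evid}
\int\mathcal L\,d\Pi\ge e^{-(C_0+C_0^2)N\delta_N^2}\quad\text{with probability tending to one.}
\end{equation}

The Hellinger distance for one observation satisfies $d_H^2=2\int(1-e^{-|u_\theta-u_\vartheta|^2/8})\,d\mu$. Hence $d_H\le d$, and by Proposition \ref{reg}A) also $d\le CR_N^2d_H$ on $\Theta_N\cup\{\theta_0\}$.

We use the tests of Le Cam and Birg\'e \cite[Section 7]{GGV00}. If a model is covered by $\mathcal N$ Hellinger balls of radius $\epsilon$, and $j$ exceeds a universal constant, then there is a test $\varphi$ with type I error at most $\mathcal Ne^{-cNj^2\epsilon^2}$ and with type II error at most $e^{-cNj^2\epsilon^2}$ at all points of the model at distance at least $j\epsilon$ from the null. Apply this to $\Theta_N$, with $\epsilon=C_1R_N^4\delta_N$ and $j$ a large constant. Then $E_{\theta_0}\varphi\to0$, and by the theorem of Fubini and the Cauchy--Schwarz inequality,
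\[
E_{\theta_0}\Big[(1-\varphi)\int_{G_N^c}(1+\|\theta\|)\,\mathcal L\,d\Pi\Big]\le Ce^{-KN\delta_N^2/2}.
\]
Markov's inequality and \eqref{evid} complete the proof.
\end{proof}

\subsubsection*{From prediction to the states}

For constants $c_0,C_1$ define
\begin{equation}\label{sieve}
\Theta_N=\big\{\theta:\ \|\theta\|_s\le C_1R_N,\ \ \|Q_{c_0L}\theta\|_1\le C_1R_NL^{(1-\alpha)/2}\big\}.
\end{equation}

\begin{lemma}\label{transfer}
Let $T_0>0$, $\alpha\ge s$, $\theta_0\in\BB_\alpha(U)$, $1\le R_N\le L$ and $N^{-1/2}\le\delta_N\le N^{-1/3}$. There is $c_0>0$ such that, for every $C_1$ and all large $N$, each $\theta\in\Theta_N$ with $d(\theta,\theta_0)\le C_1R_N^6\delta_N$ satisfies \eqref{r1}--\eqref{r3}.
\end{lemma}

\begin{proof}
Let $w=u_\theta-u_{\theta_0}$. Theorem \ref{stab}B) applies with constants depending on $U$ but not on $\theta$. By the first inequality in \eqref{crude} and the definition of $d$,
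\[
\|w(t)\|\le C\,d(\theta,\theta_0)(t-T_0)^{-1/2},\qquad T_0<t\le T_p .
\]
This proves \eqref{r3}. Put $\tau=T_0+1/L$ if $T_0<T$, and $\tau=T_0$ if $T_0=T$. In both cases
\begin{equation}\label{attau}
\|w(\tau)\|\le\epsilon_N:=C\sqrt L\,R_N^6\delta_N\le N^{-1/4}.
\end{equation}

For \eqref{r1} it suffices, by \eqref{crude}, to treat $t=0$, and we may assume $\|w(0)\|>N^{-1/8}$. Then \eqref{freq} gives $\|w(0)\|_1^2\ge2c_0L\|w(0)\|^2$, which defines $c_0$. As the low frequencies contribute at most $c_0L\|w(0)\|^2$ to the left side,
\[
c_0L\|w(0)\|^2\le\|Q_{c_0L}w(0)\|_1^2\le CR_N^2L^{1-\alpha}.
\]
This proves \eqref{r1}.

For \eqref{r2}, put $\eta=L^{-1/2}$. By \eqref{crude}, \eqref{attau} and Proposition \ref{reg}A),
\[
\|w(\eta)\|\le CLe^{-c\sqrt L},\qquad\|w(\eta)\|_s\le CL^2 .
\]
By interpolation, $\|w(\eta)\|_{s'}\le1$ for $s'=(1+s)/2$. Thus at time $\eta$ both solutions lie in a ball of $H^{s'}$ whose radius does not depend on $N$. Apply \eqref{holder} on $[\eta,\tau]$, with $s'$ in place of $s$ and $a=1$, to get
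\[
\|w(t)\|\le e^{C\sqrt L}\,\epsilon_N^{(t-\eta)/(\tau-\eta)},\qquad\eta\le t\le\tau .
\]
The exponent is at least $\min(t/T_0,1)-C\eta$. Moreover $\epsilon_N^{-C\eta}\le e^{C\sqrt L}$ and $\epsilon_N\le CL^7\delta_N$. This gives \eqref{r2} on $[\eta,\tau]$. For $t\le\eta$ it follows from \eqref{r1}, since then $\delta_N^{t/T_0}\ge e^{-C\sqrt L}$. For $t\ge\tau$ it follows from \eqref{crude} and \eqref{attau}.
\end{proof}

To finish the proof of Theorem \ref{main}, we check the hypotheses of Proposition \ref{contract} for the sets \eqref{sieve}. Lemma \ref{mass} gives \eqref{P1}. Apply \eqref{borell} to the two seminorms in \eqref{sieve}, with $x$ a large multiple of $\sqrt N\delta_N=R_N/\rho_N$. For the second seminorm, the supremum in \eqref{borell} is at most $CL^{(1-\alpha)/2}$. Its prior expectation is at most $C\rho_N$ in case (a) and at most $C\rho_NL^{1-\alpha/2}$ in case (b), and both are $O(R_NL^{(1-\alpha)/2})$. Hence $\Pi(\Theta_N^c)\le e^{-KN\delta_N^2}$ for large $C_1$. By Lemma \ref{entropy},
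\[
\log\mathcal N(\Theta_N,d,\delta_N)\le C(R_N^4+L)^2\le CR_N^8N\delta_N^2 .
\]
So the posterior concentrates on $G_N$, where Lemma \ref{transfer} gives \eqref{r1}--\eqref{r3}. Finally, by \eqref{crude},
\[
\|\bar u_N(t)-u_{\theta_0}(t)\|\le\sup_{\theta\in G_N}\|u_\theta(t)-u_{\theta_0}(t)\|+C\int_{G_N^c}(1+\|\theta\|)\,d\Pi(\theta|Z^{(N)}).
\]
The last term is at most $Ce^{-L^2}$ with probability tending to one, which is negligible. \qed

\subsection{Proof of Theorem \ref{minimax}}

Choose $s\in(1,\min(\alpha,2))$.

\textbf{Lower bounds.} Suppose that two parameters satisfy $Nd^2\to0$, and let $w$ be the difference of their solutions. By Pinsker's inequality the two laws merge in total variation. Hence, under one of them, any estimator of the state at time $t$ has error at least $\|w(t)\|/2$ with probability at least $1/2-o(1)$.

Let $\Lambda$ be the smallest square with $\nu\Lambda T_0\ge L/2+C'\sqrt L\log L$, so that
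\[
\Lambda=\frac{L}{2\nu T_0}+O(\sqrt L\log L).
\]
Apply Theorem \ref{pairs} with $r=U\Lambda^{-\alpha/2}$. The parameters $\vartheta\pm h$ lie in $\vartheta+\BB_\alpha(U)$. If $C'$ is large, then $\|w(T_0)\|\le2rN^{-1/2}$, so $Nd^2\to0$ by \eqref{crude}. On the other hand,
\[
\tfrac12\|w(0)\|=(1+o(1))\,U(2\nu T_0/L)^{\alpha/2},\qquad\tfrac12\|w(t)\|\ge N^{-t/(2T_0)}e^{-C\sqrt L\log L}\quad(t\le T_0).
\]
This proves the lower bounds in A) and B). For C), use the parameters $\vartheta\pm C'r_Ne_1$. Here $Nd^2\to0$ by \eqref{crude}, while \eqref{freq} gives $\|w(t)\|\ge2r_N$ for large $C'$.

\textbf{Upper bound in B).} By Lemma \ref{entropy}, $\BB_\alpha(U)$ contains a $1/N$-net for $d$ with at most $e^{CL^2}$ points. The uniform prior on this net satisfies the hypotheses of Proposition \ref{contract}, with $\delta_N=L/\sqrt N$, $R_N=1$ and $\Theta_N=\BB_\alpha(U)$. Let $\hat\theta$ be a draw from the corresponding posterior, and put $w=u_{\theta_0}-u_{\hat\theta}$. The ball $\BB_\alpha(U)$ is contained in a set of the form \eqref{sieve}. So by Lemma \ref{transfer} and \eqref{attau}, with probability tending to one uniformly in $\theta_0\in\BB_\alpha(U)$,
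\begin{equation}\label{pilot}
\|w(0)\|\le a:=CL^{-\alpha/2},\qquad\|w(\tau)\|\le CL^{3/2}N^{-1/2},\qquad\|w(t)\|\le e^{C\sqrt L}N^{-\min(t/T_0,1)/2}
\end{equation}
for all $t\le T_p$, where $\tau=T_0+O(1/L)$. This proves B).

\textbf{Upper bound in A).} On the event \eqref{pilot}, the estimate \eqref{convex} holds with $b=(1+o(1))L/(2T_0)$. Fix $k>0$, and take $\gamma=3/4$ and $t=k/L$. The error term in the exponent is $O(L^{-1/4})$, so
\[
\|w(t)\|\le a\,e^{-k/(2T_0)+o(1)} .
\]
Let $\Lambda=\xi L/(2\nu T_0)$ with $\xi\in(0,1)$ fixed. By \eqref{heat},
\[
\|P_\Lambda w(0)\|\le e^{\nu\Lambda t}\|e^{-\nu tA}w(0)\|\le e^{\nu\Lambda t}\big(\|w(t)\|+Ca\sqrt t\big)\le a\big(e^{-(1-\xi)k/(2T_0)}+o(1)\big).
\]
Since $k$ is arbitrary, $\|P_\Lambda w(0)\|=o(a)$, uniformly on this event. Therefore
\[
\|P_\Lambda\hat\theta-\theta_0\|\le\|P_\Lambda w(0)\|+\|Q_\Lambda\theta_0\|\le(1+o(1))\,U\Lambda^{-\alpha/2}.
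\]
Choosing $\xi$ close to $1$ proves A). The argument used only \eqref{pilot} and a fixed bound on $\|\hat\theta\|_s$. It therefore applies equally to a draw from the Gaussian posterior of Condition \ref{prior}(b) with $\rho_N=1/L$.

\textbf{Upper bound in C).} We use Le Cam's one-step method. Compute $\hat\theta$ from the first half of the sample, condition on it, and assume \eqref{pilot}. Write $\hat u=u_{\hat\theta}$. Let $I=[T_0,(T_0+\min(t,T))/2]$, which reduces to $\{T\}$ if $T_0=T$, and let $\pi_I=\Pr(t_1\in I)>0$.

For $r\in I$, let $S(r)$ be the propagator from time $r$ to time $t$ of
\[
v'+\nu Av+B(\hat u,v)+B(v,\hat u)=0 .
\]
The difference $w$ solves the same equation with right-hand side $-B(w,w)$. Interpolation with the $H^s$-bound gives $\|w\|_\infty\le C\|w\|^\eta$ for some $\eta>0$. By \eqref{bil}, the energy inequality and \eqref{pilot},
\begin{equation}\label{bias}
\sup_{r\in I}\|w(t)-S(r)w(r)\|\le C\sup_{T_0\le r\le t}\|w(r)\|^{1+\eta}=o(N^{-1/2}).
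\end{equation}

Duhamel's formula, the second bound in \eqref{bil} and the singular Gronwall inequality give $\|v(r')\|_1\le C(r'-r)^{-1/2}\|v(r)\|$. A second use of Duhamel's formula shows that $S(r):H\to H^s$ is bounded uniformly in $r\in I$, since $t-r$ is bounded below and $s<2$. As $\sum_j\lambda_j^{-s}<\infty$, the operator $S(r)$ is Hilbert--Schmidt on $H$. Thus the fields $k_j(r,\cdot)=S(r)^*e_j$ satisfy $\sum_j\|k_j(r,\cdot)\|^2\le C$.

With $i$ ranging over the $n\simeq N$ remaining observations, define
\[
\tilde u=\hat u(t)+\sum_je_j\,\frac{|\Omega|}{n\pi_I}\sum_i1_I(t_i)\,k_j(t_i,X_i)\cdot\big(Y_i-\hat u(t_i,X_i)\big).
\]
Its conditional mean is $\hat u(t)$ plus the average of $S(r)w(r)$ over $r\in I$. By \eqref{bias}, this is within $o(N^{-1/2})$ of $u_{\theta_0}(t)$. Since $w$ is bounded, the conditional variances of the coordinates of $\tilde u$ sum to at most $C/n$. Chebyshev's inequality proves C). \qed

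\subsection{Proof of Theorem \ref{zero}}

Take $s<\alpha-1$. Testing \eqref{secant} with $A^{-1}w$ gives, for parameters in a fixed ball of $H^s$,
\[
\Big|\frac12\frac d{dt}\|w\|_{-1}^2+\nu\|w\|^2\Big|\le C\|w\|\,\|w\|_{-1}.
\]
Gronwall's inequality yields $d\le C\|w(0)\|_{-1}$. The same display gives $\|w(0)\|_{-1}^2\le\|w(t)\|^2+C\int_0^T\|w\|^2$ for $t\le T$, and we may average this over $t$. Thus $d(\theta,\vartheta)\simeq\|\theta-\vartheta\|_{-1}$ on such balls.

Put $\Lambda=\rho_N^{-2}=N^{1/(\alpha+2)}$. We apply Proposition \ref{contract} with $R_N=1$ and with $\delta_N$ redefined as $\Lambda^{-(\alpha+1)/2}$, so that $N\delta_N^2=\Lambda$. The bound \eqref{P1} follows as in Lemma \ref{mass}(a), using the $H^{-1}$-norm and \eqref{small} with $\beta=\alpha+1$, $J\simeq\Lambda$. By \eqref{borell}, the sets
\[
\Theta_N=\{\|\theta\|_s\le C,\ \|P_\Lambda\theta\|_\alpha\le C,\ \|Q_\Lambda\theta\|\le C\Lambda^{-\alpha/2}\}
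\]
have the required prior mass for large $C$. In $H^{-1}$ they lie within $C\delta_N$ of the ellipsoid $\BB_\alpha(C)$, whose entropy at scale $\delta_N$ is $O(\delta_N^{-2/(\alpha+1)})=O(\Lambda)$. So the posterior concentrates on $G_N$, where
\[
\|\theta-\theta_0\|\le\Lambda^{1/2}\|\theta-\theta_0\|_{-1}+\|Q_\Lambda(\theta-\theta_0)\|\le C\Lambda^{-\alpha/2}.
\]
By \eqref{crude} this bound extends to all $t\le T_p$.

For the lower bound let $J=\lfloor\Lambda\rfloor$ and $\theta_\omega=c\delta_N\sum_{J<j\le2J}\omega_je_j$, where $\omega\in\{\pm1\}^J$. These parameters lie in $\BB_\alpha(U)$ for small $c$, and their mutual Kullback--Leibler divergences are at most $Cc^2J$. By the Varshamov--Gilbert lemma, at least $e^{c'J}$ of them are pairwise $c'c\Lambda^{-\alpha/2}$-separated in $H$, with $c'$ independent of $c$. Fano's inequality gives the claim for small $c$. \qed

\subsection{Proof of Proposition \ref{reg}}

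A) Testing \eqref{ns} with $Au$ and using \eqref{orth} gives $\frac d{dt}\|u\|_1^2\le\|f\|^2/\nu$, so $\|u(t)\|_1\le CR$. Let $\eta=1-s/2$. The product estimate $\|u\otimes u\|_{H^{1-\eta}}\le C\|u\|_1^2$ gives $\|B(u,u)\|_{-\eta}\le CR^2$. The norm of $e^{-\nu tA}:H^{-\eta}\to H^s$ is at most $Ct^{-(s+\eta)/2}$, which is integrable at $0$. Duhamel's formula now proves A), and also shows that $u$ is continuous in $H^s$.

B) This is the theorem of Foias and Temam \cite{FT79}, stated in $H^s$. On the triangle $\Sigma=\{z:|\operatorname{Im}z|\le\re z\le\eta_0\}$, the norm of $e^{-\nu zA}:H^r\to H^{r+\beta}$ is at most $C|z|^{-\beta/2}$ for $0\le\beta\le2$, and at most $1$ for $\beta=0$. Since $s>1$, we also have $\|B(v,v')\|_{s-1}\le C\|v\|_s\|v'\|_s$. For $t_0\in[0,T_p]$ consider the map
\[
v\mapsto\Big(z\mapsto e^{-\nu zA}u(t_0)+\int_0^ze^{-\nu(z-\zeta)A}\big[f-B(v(\zeta),v(\zeta))\big]\,d\zeta\Big),
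\]
with integration along the segment. It acts on continuous $H^s$-valued functions on $\Sigma$ that are holomorphic in the interior. For small $\eta_0=\eta_0(R)$, it is a contraction of the ball of radius $M=1+2CR^2$ in the supremum norm, where $CR^2$ is the bound from A).

By uniqueness, the fixed point equals $u(t_0+\cdot)$ on the real segment. By the identity theorem, the extensions for different $t_0$ agree on overlaps and solve \eqref{ns}. If $m=\min(1/2,\eta_0/(2T_p))$, the interiors of the triangles $t_0+\Sigma$ cover $D_\tau\setminus\{0\}$. Continuity at $0$ comes from the triangle with $t_0=0$. \qed

\end{document}
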